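# Order-invariant first-order logic collapses on classes of bounded expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that order-invariant first-order logic has the same expressive power as first-order logic on every class of finite structures of bounded expansion. This settles the open cases of bounded degree, bounded treewidth and planar graphs. More strongly, any two sufficiently equivalent structures from such a class can be linearly ordered so that they remain equivalent. The result does not extend to all nowhere dense classes.

## 1. Introduction

All structures are finite, over a finite relational signature. A first-order (FO) formula that uses an extra symbol $<$ is *order-invariant on a class* $\mathcal C$ if its truth value in each member of $\mathcal C$ is the same for all linear orders $<$. Gurevich showed that such formulas are in general more expressive than FO (see [Li, Theorem 5.3]). Whether this can happen on sparse structures is a long-standing question.

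**Previous results.**

- Order-invariant FO collapses to FO on words and trees (Benedikt and Segoufin [BS]), on bounded tree-depth (Eickmeyer, Elberfeld and Harwath [EEH]), on hollow trees (Grange and Segoufin [GSe]), and on bounded shrub-depth (Aoki [Ao]).
- On bounded degree and bounded treewidth [BS], and on planar graphs (Elberfeld, Frickenschmidt and Grohe [EFG]), it is contained in monadic second-order logic.
- On bounded degree, containment in FO was known for fragments: successor-invariant FO [Gr], the two-variable fragment [BG], cluster FO [GG], and local-order-invariant FO [Ao].

The bounded-degree problem is stated as open in the 2026 papers [GG, Ao]. The problem for other sparse classes is recorded in [EK].

**New results.** Write $A\equiv_k B$ if $A$ and $B$ satisfy the same sentences of quantifier rank at most $k$. A class has *bounded expansion* if its Gaifman graphs do. This includes all classes of bounded degree and all classes excluding a minor or a topological minor.

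**Theorem 1.** *Let $\mathcal C$ have bounded expansion. For every $k$ there is $q$ such that any $A,B\in\mathcal C$ with $A\equiv_q B$ admit linear orders with $(A,<)\equiv_k(B,<)$.*

**Corollary 2.** *Every formula that is order-invariant on a class of bounded expansion is equivalent on that class to an FO formula. Each such sentence can be evaluated on the class in linear time.*

Indeed, by Theorem 1 an invariant sentence of rank $k$ is constant on each of the finitely many $\equiv_q$-classes. Free variables are handled by singleton predicates. The time bound follows from linear-time FO model checking on these classes [DKT]. Tractability on bounded expansion was previously known for successor-invariant sentences [E+].

**Proposition 3.** *There are a nowhere dense class and a sentence that is order-invariant on it but is not equivalent on it to any FO sentence.*

**Method and credit.** Part of our argument parallels an idea in Koponen's work on random expansions of bounded-degree structures [Ko]. A local configuration splits into a bounded part, which is put into a closure, and an unbounded part, which has many independent copies. On those copies an expansion realizes every possible pattern, so quantification reduces to inspecting closures. Section 4 gives a deterministic analogue of this idea for bounded expansion. It lets us add sparse auxiliary relations to two equivalent structures and keep them equivalent.

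A linear order is not sparse, so Section 3 needs a further step. We cut the structure into finitely many intervals, using distance functions, so that each part of a $k$-round game stays inside a disjoint union of simpler pieces. We then put the rare pieces first, and put a saturated family of frequent pieces at both ends. This makes the order on the remaining pieces irrelevant.

Ordering by distance goes back to Grohe and Schwentick [GSc]. Placing frequent patterns at the ends of an order appears in [BG, GG]. Our recursive covers follow [GKS], and Lemma 7 extends the closure lemma of [D+].

## 2. Preliminaries

Paths and distances refer to the Gaifman graph. A *$k$-type* is an $\equiv_k$-class. We use Ehrenfeucht–Fraïssé games freely. We also use Gaifman's theorem [Ga]: a formula of rank $q$ is equivalent to a Boolean combination of basic local sentences and formulas that are $7^q$-local around its free variables.

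Let $\prec$ be a linear order on the vertices.

- $\mathrm{WR}_r[v]$ is the set of $u$ such that some $v$–$u$ path of length at most $r$ has minimum $u$. It contains $v$.
- $\mathrm{SR}_r[v]$ is the set of $u\prec v$ such that some $v$–$u$ path of length at most $r$ has all inner vertices $\succ v$.
- An *$r$-fan* from $v$ to a set $X$ is a family of paths of length at most $r$ from $v$ to $X\setminus\{v\}$ that pairwise share only $v$.
- $\mathrm{adm}_r$ is the largest size of an $r$-fan from a vertex to the set of its predecessors.

Concatenating paths gives:

**(W)** If $a\in \mathrm{WR}_r[v]$, $b\in \mathrm{WR}_s[v]$ and $a\preceq b$, then $a\in \mathrm{WR}_{r+s}[b]$. If $a\in \mathrm{WR}_r[b]$ and $b\in \mathrm{WR}_s[v]$, then $a\in \mathrm{WR}_{r+s}[v]$.

The *$r$-projection* of $v\notin X$ on $X$ consists of the vertices of $X$ reachable from $v$ by a path of length at most $r$ with no other vertex in $X$. If no vertex outside $X$ has an $r$-fan to $X$ of size greater than $\theta$, then all $r$-projections have size at most $\theta^r$. To see this, prune a breadth-first tree of such paths to the branches ending in $X$; each node has at most $\theta$ children. In particular, $|\mathrm{SR}_r[v]|\le \mathrm{adm}_r^r$.

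Cutting a path at its successive minima shows that $\mathrm{WR}_r$ is definable from $\mathrm{SR}_1,\dots,\mathrm{SR}_r$, and that $|\mathrm{WR}_r[v]|\le(1+\mathrm{adm}_r^r)^r$.

We need two known facts about a class of bounded expansion.

First, there is a nondecreasing function $c$ such that each member has a single *reference order* $\lhd$ with $|\mathrm{WR}^{\lhd}_r[v]|\le c(r)$ for all $r$ and $v$ [HK]. Taking the minimum of each path gives:

**(R)** In an $r$-fan from $v$, at most $c(r)$ paths contain a vertex $\lhd v$.

Second, fix $\rho$ and $w$, and order each member so that all sets $\mathrm{WR}_\rho[v]$ have size at most $w$. Joining each $v$ to the other vertices of $\mathrm{WR}_\rho[v]$ preserves bounded expansion. The new graph is a depth-$\rho$ minor of the lexicographic product with $K_w$, and both operations preserve bounded expansion [NO].

Fix a binary relation $E$ of the signature, adding an empty one if necessary. A *decoration* of a structure consists of:

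- a linear order $\prec$;
- a proper colouring of the Gaifman graph;
- a function $g$ choosing an $E$-successor for every vertex that has one.

The *$\rho$-expansion* adds the colours, the graph of $g$, and the relations $u\in\mathrm{SR}_r[v]$ for $r\le\rho$. It does not add $\prec$ itself.

**Theorem 4 (transfer).** *For every class $\mathcal C$ of bounded expansion there is a function $D$ with the following property. For all $\rho,k\geq1$ there is $q$ such that any $A\equiv_q B$ in $\mathcal C$ have decorations that use $D(1)+1$ colours, satisfy $\mathrm{adm}_r\le D(r)$ for $r\le\rho$, and have $\equiv_k$-equivalent $\rho$-expansions.*

We prove this in Section 4.

## 3. Proof of Theorem 1

Fix $\mathcal C$ and $k$. We expand $A$ and $B$ in a fixed finite number of steps. Each step adds definable relations, applies Theorem 4, or names boundedly many elements matched by moves of the game. The signatures, and the classes of possible expansions, do not depend on the rank to be preserved. So, choosing ranks backwards, we may assume at every step that the two expansions are equivalent to as high a rank as needed.

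"Definable" means definable in the current expansion, by the same formula in $A$ and $B$. Paths and distances refer to the original Gaifman graph $G$.

### 3.1 Absorption

Let $\Sigma,\Lambda$ be finite sets. A *multi-order* is a finite $\Sigma$-labelled set with one linear order for each $\lambda\in\Lambda$. In $I\oplus J$, every order puts $I$ before $J$.

**Lemma 5.** *For each $\Gamma\subseteq\Sigma$ there is a $\Gamma$-labelled multi-order $J_\Gamma$ such that $J_\Gamma\oplus I\oplus J_\Gamma\equiv_k J_\Gamma$ for every $\Gamma$-labelled multi-order $I$.*

*Proof.* The $k$-types of $\Gamma$-labelled multi-orders form a finite monoid $M$. For $n=2^k$, linear orders of lengths $n$ and $n+1$ are $k$-equivalent. Hence $x^n=x^{n+1}$ for all $x\in M$.

Choose an idempotent $e$ with $|eMe|$ minimal, and let $x\in eMe$. Then $f=x^n$ is idempotent and $fMf\subseteq eMe$, so these sets are equal. Thus $e=fe=f$, and $x=xe=x^{n+1}=e$. Take $J_\Gamma$ of type $e$. ∎

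Let $t=2\max_\Gamma|J_\Gamma|$. Given a labelled set, let $\Gamma$ consist of the labels occurring more than $t$ times. Let $P$ consist of the elements with other labels, sorted by label in the same way in all orders. *Designate* the elements of $P$, and further elements forming two disjoint copies of $J_\Gamma$.

The number of designated elements is bounded. However the remaining elements $I$ are ordered, the $k$-type of
$$P\oplus J_\Gamma\oplus I\oplus J_\Gamma \tag{1}$$
depends only on the label counts truncated at $t+1$.

### 3.2 Cells and zones

Put $R=2^k$ and $w=(1+D(4R+1)^{4R+1})^{4R+1}$. An *address* is a word of length at most $w$ over $6^w$ symbols. Let $m$ be the number of addresses, and put $\rho^*=2R+4Rm$.

Apply Theorem 4 with $\rho=4\rho^*$. This gives an order $\prec$, fixed for the rest of this section. Add the relations $\mathrm{WR}_r$ for $r\le4\rho^*$. By (W), the order $\prec$ is definable within each $\mathrm{WR}_{2\rho^*}[v]$.

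Apply Theorem 4 again to get a proper colouring $\kappa$ of the enlarged Gaifman graph. By (W), $\kappa$ is injective on each $\mathrm{WR}_{2\rho^*}[b]$. Hence:

**(N)** If $a\preceq b$ both lie in some $\mathrm{WR}_{\rho^*}[v]$, then $a$ is determined by $b$ and $\kappa(a)$.

We also need a definable colouring $\gamma$, with only $6^w$ colours, that distinguishes $v$ from every other member of $\mathrm{WR}_{4R+1}[v]$. Use Cole–Vishkin reduction [CV]. For $a\le w$, let $\phi_a(v)$ be the $a$-th such member. Starting from $\kappa$, replace the colour of $v$ by the position and value of its first bit that differs from the colour of $\phi_a(v)$. Use the first bit if $\phi_a(v)$ is undefined. This keeps $v$ and $\phi_a(v)$ distinguished, and a bounded number of rounds leaves six colours. Let $\gamma$ be the product of these colourings over $a$.

**Cells.** The top cell is the whole universe. It has the empty address and no root. For a cell $C$, let $C^\circ$ be $C$ without its root. For $v\in C^\circ$, let $\mu(v)$ be the $\prec$-minimum of the $R$-ball of $v$ in $G[C^\circ]$.

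For each value $u$ of $\mu$, the union of the balls of the vertices $v$ with $\mu(v)=u$ is a *child* of $C$, with root $u$. Its address is the address of $C$ followed by $\gamma(u)$. An *$\alpha$-cell* is a cell with address $\alpha$, and $U_\alpha$ is the union of the $\alpha$-cells.

The root of a cell lies in $\mathrm{WR}_{2R}[v]$ for every $v$ in the cell. The roots along a branch are distinct, so the depth is at most $w$. If two children of a cell intersect or are adjacent, the smaller root is in $\mathrm{WR}_{4R+1}$ of the larger, so their $\gamma$-colours differ. By induction, distinct $\alpha$-cells are disjoint and nonadjacent. The relation "$v$ lies in the $\alpha$-cell with root $u$" is definable.

For a $\beta$-cell $C$, a $\gamma$-colour $i$ and $v\in C^\circ$, put
$$f_{\beta i}(v)=\min\bigl(R+1,\ \operatorname{dist}_{G[C^\circ]}(v,\{x\in C^\circ:\gamma(\mu(x))=i\})\bigr).$$
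Then $C\cap U_{\beta i}=\{v\in C^\circ:f_{\beta i}(v)\le R\}$. Every $v\in C^\circ$ has $f_{\beta i}(v)=0$ for some $i$.

**Zones.** The *sort* of a cell with root $u$ records the $\kappa$-colours of $\mathrm{WR}_d[u]$, listed in $\prec$-order, for every $d\le\rho^*$. It also records the $\kappa$-colour of the parent's root, if there is one. The *zone* of a vertex $v$ records:

- the $\kappa$-colours of $\mathrm{WR}_{2R}[v]$, in $\prec$-order;
- the addresses and sorts of the cells containing $v$, and which of these cells have root $v$;
- all values $f_{\beta i}(v)$ that are defined.

There are boundedly many zones, each definable. Fix an order on the zones. Every linear order $<$ considered below sorts vertices first by zone.

For a cell $C$ and $Q\subseteq C^\circ$, let $\langle Q\rangle$ be the substructure on $Q$ and the roots of $C$ and its ancestors, with these roots named as constants. It carries the original relations, the zones and $<$. The cell $C$ will be clear from context. The *type of $Q$* is the $k$-type of $\langle Q\rangle$.

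**Lemma 6.** *For a $\beta$-cell $C$, the type of $C^\circ$ is determined by the types of the sets $C\cap U_{\beta i}$.*

*Proof.* Put $d(v,v')=\max_i|f_{\beta i}(v)-f_{\beta i}(v')|$. This pseudometric depends only on zones, and is at most $1$ on edges of $G[C^\circ]$.

Consider two cells for which the given types agree. Duplicator answers constants by constants. She divides the other pebbles into groups, each with its own copy of the game on some $\langle C\cap U_{\beta i}\rangle$.

In round $t$, a pebble within $d$-distance $2^{k-t}$ of an earlier pebble joins that pebble's group. Otherwise it starts a new group, with an $i$ for which $f_{\beta i}$ vanishes on it. Later members of this group have $f_{\beta i}\le\sum_t 2^{k-t}<R$, so they are legal moves in its game. Answers preserve zones, and hence $d$.

By induction, after round $t$ different groups are at distance greater than $2^{k-t}$. At the end, pebbles in different groups are therefore nonadjacent and in different zones. No original relation links them, and their zones determine their order. So Duplicator wins. ∎

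### 3.3 Keys

We give each vertex a *key*: its zone, followed by a word whose letters are vertices or *tags*, which are bounded integers. Initially the word for $v$ lists $\mathrm{WR}_{2R}[v]$ in $\prec$-order. We maintain the following for a current radius $\varrho\le\rho^*$, initially $2R$.

- **(K1)** Keys in one zone have the same length. At each position they all have tags, or all have vertices of the same $\kappa$-colour.
- **(K2)** The vertex letters of the key of $v$ are $\prec$-increasing, include $\mathrm{WR}_{2R}[v]$, and lie in $\mathrm{WR}_\varrho[v]$. The last is $v$.
- **(K3)** For $b\in\mathrm{WR}_{2R}[v]$, the part of the key before $b$ is determined by $b$ and the zone.
- **(K4)** Every letter is a definable function of $v$.

Initially, (K3) follows from (N).

An order $<$ is *compatible* with the keys if it arises as follows. For each prefix $p$, choose any linear order $<_p$ on the vertices. Compare two keys at their first difference. Compare zones and tags by their fixed orders, and vertices following the common prefix $p$ by $<_p$. Compatible orders always exist.

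We change keys only by *insertion*. At one position in all keys of a zone, immediately before a vertex letter $b$, we insert a letter determined by $b$ and the preceding prefix $p$. This preserves (K3). Moreover, every order compatible with the new keys is compatible with the old ones, since the inserted letter only restricts the choice of $<_p$.

Call the types of a family of sets *settled* if they are the same for all compatible orders and are definable from the vertex indexing the set. For a single unindexed set, they must be definable by sentences. Settled types stay settled under insertion and further expansion. The roots along a branch lie in different zones, so the type of the empty subset of any $C^\circ$ is settled from the start.

### 3.4 Settling all types

Process the nonempty addresses $\alpha=\beta i$ in order of decreasing length. When processing $\alpha$, we settle the types of $C\cap U_\alpha$ for all $\beta$-cells $C$.

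By Lemma 6 and the earlier steps, the types of $C_1^\circ$ are already settled for all $\alpha$-cells $C_1$. Forgetting the name of the root gives the type of $C_1$ as a subset of its parent.

**Step 1: align the keys.** Let $v$ lie in the $\alpha$-cell with root $u$. List $\mathrm{WR}_{\varrho+2R}[u]$ as $u_1\prec\dots\prec u_h=u$. By (W), this list contains all vertex letters preceding $u$ in the key of $v$, and is contained in $\mathrm{WR}_{\varrho+4R}[v]$.

For $a=h-1,\dots,1$, insert $u_a$ immediately before $u_{a+1}$ if it is missing. The zone determines which letters are missing, and (N) shows that these insertions are allowed. Increase $\varrho$ by $4R$. This happens at most $m$ times, so $\varrho\le\rho^*$.

Let $\zeta(v)$ consist of the zone of $v$ and the tags now preceding $u$. By (K3) and (K4), within an $\alpha$-cell $\zeta$ is a function of the zone, definable from the root. So the types of the $\alpha$-cells remain settled when we add predicates for $\zeta$. We include these predicates throughout Step 2.

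**Step 2: combine the cells.** Treat each sort of $\alpha$-cell separately. The sort determines $h$ and the index $e_0$ for which $u_{e_0}$ is the parent's root. Put $e_0=0$ if the parent is the top cell.

For $e_0\le e\le h$, an *$e$-block* is the union of the $\alpha$-cells of this sort with a given $u_e$, and is indexed by $u_e$. The $0$-block is the union of all of them. By (N), the blocks are nested. The $h$-blocks are cells, and the $e_0$-blocks are the parts of the sets $C\cap U_\alpha$ belonging to this sort.

Suppose that $e>e_0$ and that the types of the $e$-blocks are settled. Let $Q$ be an $(e-1)$-block. The *lane* of $v\in Q$ consists of its zone and the tags preceding $u_e$. It is determined by $\zeta(v)$, because all insertions made so far in Step 2 came after $u_e$.

All keys in $Q$ have the same vertex letters before $u_e$. Hence vertices in different lanes are ordered according to their lanes. Within a lane, vertices of different $e$-blocks are ordered by a linear order on the $e$-blocks. The position of a block that does not meet the lane is irrelevant.

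We thus get a multi-order whose elements are the $e$-blocks in $Q$, labelled by their types, with one order per lane. Its $k$-type determines the type of $Q$. Indeed, Duplicator plays the game on the multi-orders to select a block, and then plays the game inside that block. No original relation links two blocks.

Designate $e$-blocks as in Section 3.1. The list of labels required is definable from $u_{e-1}$ and has bounded length. Choose the blocks one at a time, simultaneously for all $Q$, by applying Theorem 4 to the relation

> $x$ indexes an $(e-1)$-block, and $y$ indexes an unchosen $e$-block in it with the next required label.

Here $x\in\mathrm{WR}_{2\rho^*}[y]$, so the enlarged Gaifman graph does not change. If $e=1$, name the boundedly many choices directly.

Now insert a tag immediately before $u_e$. It gives the position of the $e$-block in arrangement (1), in the order belonging to the lane. All undesignated blocks share the one position of $I$.

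For every compatible order, the multi-order can now be taken to have the form (1). So its type depends only on truncated label counts, which are definable. This settles the types of the $(e-1)$-blocks.

Continue down to $e_0$. Different sorts occupy different zones and are nonadjacent, so their types together determine the type of $C\cap U_\alpha$. This completes the processing of $\alpha$.

Finally, Lemma 6 settles the type of the top cell. That type is defined by sentences on which the expansions of $A$ and $B$ agree. Any compatible orders therefore satisfy $(A,<)\equiv_k(B,<)$. ∎

## 4. Proof of the transfer theorem

This section is independent of Section 3. All *types* here are types in undecorated structures. The sets $\mathrm{SR}$ refer to the order $\prec$ of a decoration.

Put $\theta(r)=c(r)(1+2^{r+2})$ and $D(r)=c(r)+\theta(r)$. Call $X$ *closed* if, for every $r\ge1$, no vertex outside $X$ has an $r$-fan to $X$ of size greater than $\theta(r)$.

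**Lemma 7.** *For finitely many $i\ge1$, let $\rho_i,b_i\geq 1$, and let $\Gamma_i(u)$ be a set of at most $b_i$ vertices for each vertex $u$. Put $\eta_i=c(\rho_i)(1+2^{i+2}b_i)$. Every $X_0$ has a closed superset $X$, with $|X|\le2|X_0|$, such that $\Gamma_i(u)\subseteq X$ whenever $u$ has a $\rho_i$-fan to $X$ of size greater than $\eta_i$.*

*Proof.* Add the required vertices until no condition is violated. Fans remain fans as $X$ grows.

Suppose $u$ has an $r$-fan of size greater than $\eta>c(r)$ to the final $X$. By (R), $u\in\mathrm{WR}^{\lhd}_r[x]$ for more than $\eta-c(r)$ vertices $x\in X$. So there are at most $c(r)|X|/(\eta-c(r))$ such $u$. Therefore
$$|X|\le|X_0|+\sum_{r\ge1}2^{-r-2}|X|+\sum_{i\ge1}2^{-i-2}|X|=|X_0|+|X|/2. \qquad ∎$$

### 4.1 Constants

Fix $\rho$ and $k$. Put $\rho_0=\rho$, $q_0=e_0=0$, $D_0=D(\rho)$ and $\ell_0=k(2+D_0^\rho)$. For $j=1,\dots,k$, choose the following in order.

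1. $s_j=2\ell_{j-1}$, $\ r_j=2\rho_{j-1}+2\cdot7^{q_{j-1}}+2$, and $\rho_j=(s_j+1)r_j+1$.
2. $\xi_j=\theta(2r_j)^{2r_j}$, $\ w_j=s_j(\xi_j+2)+1$, and $M_j=s_j(\xi_j+1)^{2r_j}+1$.
3. A large rank $p_j$, and then the bound $n_j\geq 1$ of Section 4.2.
4. $e_j=(c(2\rho_j)+1)\sum_{i=1}^j n_iw_is_i$ and $D_j=D(\rho_j)+e_j$.
5. $b_j=n_js_j(\xi_j+w_j)$, $\ \eta_j$ as in Lemma 7, and $t_j=c(\rho_j)+e_j+\eta_j+w_j$.
6. The bound $\ell_j$ of Section 4.4, and then a large rank $q_j$.

Finally choose a large $p_{k+1}$.

"Large" means large in terms of all constants chosen earlier. Each use of such a rank transfers a number of vertices, and statements about them, whose sizes are bounded by earlier constants.

### 4.2 Generic decorations

The following definitions proceed by induction on the *level* $j$. Decorations use $D(1)+1$ colours. A decoration is *$0$-generic* if $\mathrm{adm}_r\le D(r)$ for $r\le\rho$. A set is *$0$-sealed* if it is closed.

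For disjoint tuples $S,Y$, the level-$j$ *ball* $N(Y)$ over $S$ is the set of vertices within distance $r_j$ of $Y$ after deleting $S$. The level and the tuple $S$ will be clear from context.

A *source* of level $j$ consists of a $(j-1)$-generically decorated $A\in\mathcal C$ and disjoint repetition-free tuples $S,Y$, with $1\le|Y|\le s_j$ and $|S|\le s_j\xi_j$, such that:

- **(S1)** $N(Y)$ induces a connected graph of diameter less than $\rho_j$, and each vertex of $S$ has a neighbour in it.
- **(S2)** If a path of length at most $\rho_{j-1}$ from $v\in Y$ meets $S$ only at its end $z$, then $z\prec v$.
- **(S3)** $Y=X\cap N(Y)$ for some $(j-1)$-sealed set $X$.

Its *pattern* $\pi$ records the $p_j$-type of $(S,Y)$, the colours on $S\cup Y$, the order on $Y$, and the pairs $(v,g(v))$ in $Y\times(S\cup Y)$. The number of patterns is bounded in terms of $p_j$ and earlier constants.

Let $T$ be a tuple in a decorated member of $\mathcal C$. We call $T$ the *base* of the pair $(T,\pi)$.

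- A *candidate* for $(T,\pi)$ is a tuple $Z$ such that $(T,Z)$ has the recorded type.
- The pair is *abundant* if it has $t_j$ candidates with pairwise disjoint balls.
- It is a *demand* if it is abundant and $T$ has the recorded colours.
- A *witness* is a candidate with the recorded colours, order and $g$-pairs, such that $T\prec Z\prec N(Z)\setminus Z$ elementwise.
- A demand is *met* if it has $w_j$ witnesses with pairwise disjoint balls.

A decoration is *$j$-generic* if it is $(j-1)$-generic, $\mathrm{adm}_{\rho_j}\le D_j$, and all demands of level $j$ are met.

In a $j$-generic decoration, a closed set $X$ is *$j$-sealed* if the following holds for every abundant pair $(T,\pi)$ of level $i\le j$ with $T$ nonempty. If every vertex of $T$ has a $\rho_i$-fan to $X$ of size greater than $\eta_i$, then $T\subseteq X$; and if the pair is also a demand, then $X$ contains witnesses meeting it.

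**The bound $n_j$.** Let $(T,\pi)$ be abundant at level $j$, and let $u$ be the $\lhd$-last vertex of $T$. Candidates satisfy (S1). By (R) and $t_j>c(\rho_j)$, some candidate's ball lies entirely after $u$ in $\lhd$. Hence $T\subseteq\mathrm{WR}^{\lhd}_{\rho_j+1}[u]$.

So there is a bound $n_j$, independent of $t_j$, on the number of abundant level-$j$ pairs with a given last vertex, and on the number with empty base.

Apply Lemma 7 with $\Gamma_i(u)$ consisting of the bases of the abundant level-$i$ pairs with last vertex $u$, together with witnesses meeting those that are demands. It follows that **every set $X_0$ in a $j$-generic decoration has a $j$-sealed superset of size at most $2|X_0|$.**

We also allow a special source of level $k+1$. Here $A$ is $k$-generic, $S$ is empty, $Y$ is $k$-sealed, the ball is the whole structure, and (S1) and the size restrictions are dropped. It creates no demands.

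All these notions make sense when only an initial segment of a decoration has been constructed. The remaining vertices count as later than that segment.

**Lemma 8.** *Let $Z$ be a witness over $T$ for the pattern of a level-$j$ source $(A,S,Y)$, where $j\le k+1$ and $T$ has the recorded colours. Let $h:SY\to TZ$ be the natural map, and let $r\le\rho_{j-1}$.*

*(a) For $v\in Y$, the largest $r$-fan from $h(v)$ to its predecessors is no larger than that from $v$.*

*(b) No vertex outside $Z$ has an $r$-fan to $Z$ of size greater than $\theta(r)$ that avoids $T$.*

*(c) If $v\in Y$ and $\mathrm{SR}_r[v]\subseteq S\cup Y$, then $\mathrm{SR}_r[h(v)]=h(\mathrm{SR}_r[v])$.*

*(d) Let $(T_1,\pi_1)$ be a demand of level $i<j$ with $T_1\not\subseteq T$. If more than $\eta_i$ of its candidates have pairwise disjoint balls that avoid $T$ and meet $Z$, then it is met.*

*Proof.* Equality of $p_j$-types gives each bounded configuration on one side a *counterpart* on the other, which meets the named tuples in corresponding places.

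Consider a path of length at most $r$ from $h(v)$ to a predecessor, with all inner vertices after $h(v)$. Its inner vertices avoid $T$, so they lie in $N(Z)$. Its end lies in $T\cup Z$, since $Z\prec N(Z)\setminus Z$. Its counterpart therefore ends at a predecessor of $v$, by (S2) or by the copied order.

(a) Truncate each path of a fan at its first vertex preceding $h(v)$, and take a counterpart of the fan. It suffices to transfer at most $D_{j-1}+1$ paths.

(b) The counterpart of such a vertex lies in $N(Y)\setminus Y$, hence outside the closed set $X$ of (S3). It has too large a fan to $X$.

(c) Suppose the counterpart of the path above had an inner vertex before $v$. The first such vertex would lie in $\mathrm{SR}_r[v]\setminus S\subseteq Y$, contradicting the copied order. This proves $\subseteq$.

Conversely, by (S2), a path witnessing $y\in\mathrm{SR}_r[v]$ has no inner vertex in $S$. The inner vertices of its counterpart lie in $N(Z)$ and come after $h(v)$, while $h(y)\prec h(v)$.

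(d) By (S1) for the level-$i$ candidates, $T_1\subseteq T\cup N(Z)$, and every vertex of $T_1$ has a $\rho_i$-fan to $Z$ of size greater than $\eta_i$. Choose a counterpart $S_1$ in $A$ that has the corresponding properties and makes $(S_1,\pi_1)$ abundant.

Sealing gives $S_1\subseteq X$, so $S_1\subseteq S\cup Y$ and $h(S_1)=T_1$. The colours therefore agree, and $(S_1,\pi_1)$ is a demand. So $X$ contains $w_i$ witnesses $W$ for it with disjoint balls.

Since $T_1\not\subseteq T$, there is $u\in S_1\cap Y$. Every vertex of $N(W)$ comes after $u$, and is reached from $u$ through $N(W)$ in at most $\rho_i$ steps. By (S2), $N(W)$ avoids $S$. Hence $N(W)\subseteq N(Y)$ and $W\subseteq Y$.

By equality of types, the tuples $h(W)$ are candidates for $(T_1,\pi_1)$ with disjoint balls contained in $N(Z)$. Also $N(h(W))\cap Z=h(N(W)\cap Y)$. Their colours and $g$-pairs are copied. Each required order comparison is either copied within $Z$, or follows from $T\prec Z\prec N(Z)\setminus Z$. So they are witnesses. ∎

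### 4.3 Constructing generic decorations

**Lemma 9.** *Every $B\in\mathcal C$ has a $k$-generic decoration.*

*Moreover, let $(A,\varnothing,Y)$ be a source of level $k+1$ such that $Y$ contains witnesses meeting all demands with empty base. If $(A,Y)\equiv_{p_{k+1}}(B,Z)$, the decoration can be chosen so that $Z$ is a witness for its pattern.*

*Proof.* To *place* a vertex is to append it to $\prec$ and choose its colour and $g$-value. There is an initial stage, followed by one stage for each vertex $u$, in reference order.

At the initial stage, treat the demands with empty base. At stage $u$, first place $u$ if it is unplaced, with a colour not used by its placed neighbours. Then treat the demands whose base has $\lhd$-last vertex $u$. Within each stage, treat demands in order of increasing level.

To treat a level-$i$ demand that is not yet met, choose $w_i$ candidates whose balls are pairwise disjoint and wholly unplaced. Place these candidates one after another according to the pattern, choosing unrecorded $g$-values arbitrarily. Call them *patches* of level $i$. They remain witnesses from then on, and the colouring stays proper.

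For the second assertion, replace the initial stage by placing $Z$ as a patch of level $k+1$. The demands with empty base are the same in $A$ and $B$, and the copied witnesses meet them.

We must verify the admissibility bounds and show that all choices are possible. Regard the initial stage as $u=-\infty$. During stage $u$, let $v\unrhd u$ and $0\le i\le k$. Let $V_i(v)$ be the set of vertices reachable from $v$ by paths of length at most $\rho_i$ whose vertices are all $\unrhd v$.

**Claim.** *Among the patches placed so far, those of level at most $i$ cover at most $e_i$ vertices of $V_i(v)$. At most one patch of level greater than $i$ meets $V_i(v)$ and has a base not containing $v$.*

Suppose a patch of level at most $i$, placed at a stage $u'\ne-\infty$, meets $V_i(v)$. Its ball was then unplaced, so it lies after $u'$ in $\lhd$. By (S1), $u'\in\mathrm{WR}^{\lhd}_{2\rho_i}[v]$. Thus at most $c(2\rho_i)+1$ stages contribute, which gives the bound $e_i$.

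All bases used so far consist of vertices $\unlhd u$. So a base not containing $v$ avoids $V_i(v)$. Two patches as in the second statement would be joined by a path of length at most $2\rho_i$ avoiding both bases. The ball of the later patch would then meet the earlier patch, which is impossible. This proves the claim.

**Admissibility.** Let either $i=0$ and $r\le\rho$, or $i\ge1$ and $r=\rho_i$. If $v$ lies in a patch of level greater than $i$, Lemma 8(a) gives the required bound.

Otherwise, consider an $r$-fan from $v$ to its predecessors at the moment $v$ is placed. By (R), all but $c(r)$ of its paths have only vertices $\unrhd v$. These paths lie in $V_i(v)$ and end in patches. No base used so far contains $v$. By the claim, all but $e_i$ of them end in a single patch of higher level and avoid its base. By Lemma 8(b), there are at most $\theta(r)$ of those.

The fan thus has size at most $D(r)+e_i$, as required. The case $i=0$, $r=1$ also shows that a colour is always available.

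**Demands.** Consider a level-$i$ demand, with $t_i$ candidates whose balls are disjoint. At the initial stage at most $e_i$ vertices have been placed, so $w_i$ of these balls are unplaced.

At stage $u$, all but $c(\rho_i)$ of the balls lie after $u$ in $\lhd$, by (R). These balls lie in $V_i(u)$, and their placed vertices belong to patches. At most $e_i$ of them meet patches of level at most $i$.

Patches of higher level come from earlier stages. Their bases contain neither $u$ nor any vertex of these balls. By the claim, at most one such patch meets these balls. If it meets more than $\eta_i$ of them, the demand is already met, by Lemma 8(d). Otherwise at least $t_i-c(\rho_i)-e_i-\eta_i=w_i$ balls are unplaced. ∎

### 4.4 The game

Work in $k$-generic decorations. Let $\mathrm{out}_j(v)$ consist of $\mathrm{SR}_{\rho_j}[v]$ and, if it is defined, $g(v)$. Extend this notation to sets by taking unions.

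Let $\bar a$ have length at most $k$. Its *$0$-frame* is the set of its entries. For $j\ge1$, a *$j$-frame* is a set $F$ with a chain $\bar a\subseteq K_0\subseteq\dots\subseteq K_{M_j}=F$ such that:

- **(F1)** All $2r_j$-projections on each $K_i$ have size at most $\xi_j$.
- **(F2)** $\mathrm{out}_j(K_i)\subseteq K_{i+1}$.
- **(F3)** Take any tuple $S$ from $K_i$ and any $p_j$-type of a pair $(S,Y)$ of the sizes allowed in a level-$j$ source. Consider its realizations $Y$ whose balls avoid $K_i$. Then $K_{i+1}$ contains a family of these with pairwise disjoint balls that either has size $t_j$ or is inclusion-maximal.

Frames exist: alternately add the required vertices and take a closed superset. There is a bound $\ell_j$, depending only on earlier constants, such that they can be chosen with $|F\cup\mathrm{out}_j(F)|\le\ell_j$. We include this bound in the definition.

A *$j$-position* for $(\bar a,\bar b)$ consists of a $j$-frame $F$ for $\bar a$ and an injection $h:F\cup\mathrm{out}_j(F)\to B$ such that:

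- $h(\bar a)=\bar b$, and $h$ preserves the $q_j$-type of its domain;
- $h$ is *faithful* on $F$. That is, for $v\in F$ it preserves the colour, satisfies $g(h(v))=h(g(v))$ where defined, and satisfies $\mathrm{SR}_r[h(v)]=h(\mathrm{SR}_r[v])$ for $r\le\rho_j$.

The image of the chain is again a frame. Conditions (F1) and (F3) follow from the type, and (F2) from faithfulness. So positions are symmetric in $A$ and $B$. A $0$-position gives a partial isomorphism of the $\rho$-expansions.

**Lemma 10.** *From a $j$-position with $j\ge1$ and $|\bar a|<k$, Duplicator can answer any move and reach a $(j-1)$-position.*

*Proof.* By symmetry, suppose Spoiler picks $a\in A$. Take a $(j-1)$-frame $F'$ for $\bar aa$. Take a $(j-1)$-sealed set $X\supseteq F'\cup\mathrm{out}_{j-1}(F')$ with $|X|\le s_j$.

**Separating the bounded part.** We claim that some $i<M_j$ satisfies:

$(*)$ In $A-K_i$, every vertex of $X\setminus K_i$ is at distance greater than $2r_j$ from $K_{i+1}\setminus K_i$.

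Fix $v\in X$. While $v\notin K_i$, let $\nu_d$ count the vertices of $K_i$ whose shortest path from $v$ with no other vertex in $K_i$ has length $d$. By (F1), the vector $(\nu_1,\dots,\nu_{2r_j})$ has entries at most $\xi_j$.

If $v$ does not violate $(*)$ at $i$, the vector is unchanged at $i+1$. If it violates $(*)$ with least distance $d\ge1$, then $\nu_d$ increases and the earlier entries stay the same. Distance $0$ occurs at most once. So $v$ causes at most $(\xi_j+1)^{2r_j}$ violations, and the claim follows from the choice of $M_j$.

Fix such an $i$ and write $K=K_i$. Divide $X\setminus K$ into *parts*: the connected components of the relation "at distance at most $r_j$ in $A-K$". For a part $Y$, let $S_Y$ list the vertices of $K$ adjacent to the $r_j$-ball of $Y$ in $A-K$. This ball is then $N(Y)$ over $S_Y$.

**Each part gives a demand in $B$.** By (F1), $|S_Y|\le s_j\xi_j$. Conditions (S1) and (S3) hold by construction.

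Suppose (S2) fails for a path from $v\in Y$ to $z\in S_Y$, so that $v\prec z$. The path meets $K$ only in $z$. Follow it from $z$ to its first vertex preceding $z$. That vertex lies in $\mathrm{SR}_{\rho_{j-1}}[z]\setminus K\subseteq K_{i+1}\setminus K$, contradicting $(*)$.

So $(A,S_Y,Y)$ is a source. Let $\pi_Y$ be its pattern. By $(*)$, $N(Y)$ is disjoint from all balls of the family in (F3) for its type. That family is therefore not maximal, and so has size $t_j$. Applying $h$ shows that $(h(S_Y),\pi_Y)$ is a demand in $B$.

**Choosing the answer.** Put $K'=(X\cap K)\cup\bigcup_Y S_Y$, so $|K'|\le s_j(\xi_j+1)$. For each part $Y$ in turn, choose a witness $Z_Y$ whose ball avoids $h(K')$ and all witnesses chosen earlier. This is possible by the choice of $w_j$.

Let $h'$ agree with $h$ on $K'$ and map each $Y$ to $Z_Y$. The parts are at pairwise distance greater than $r_j$ in $A-K'$. So are their images in $B-h(K')$.

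The map $h'$ preserves $q_{j-1}$-types. To see this, delete $K'$ and $h(K')$, recording tuples that involve deleted elements by new relations of lower arity. Apply Gaifman's theorem to the resulting structures. The basic local sentences agree because $h$ preserves the $q_j$-type of $K'$.

The $7^{q_{j-1}}$-neighbourhoods of the parts are disjoint and nonadjacent, as are those of their images. On the neighbourhoods of $Y$ and $Z_Y$, all new relations involving $K'\setminus S_Y$ or its image are empty. Equality of the $p_j$-types of $(S_Y,Y)$ and $(h(S_Y),Z_Y)$ therefore makes these neighbourhoods equivalent to the required rank. So the local formulas agree too.

It remains to check faithfulness on $F'$. For $v\in F'\cap K$, we have $\mathrm{out}_{j-1}(v)\subseteq X\cap K_{i+1}=X\cap K$ by $(*)$, so faithfulness is inherited from $h$.

For $v\in F'\cap Y$, condition (S2) and the fact that $g$ follows $E$ give
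$$\mathrm{out}_{j-1}(v)\subseteq X\cap(N(Y)\cup S_Y)\subseteq Y\cup S_Y.$$
The colour and $g$-value are therefore copied, and Lemma 8(c) applies. Duplicator answers $h'(a)$. ∎

*Proof of Theorem 4.* Put $q=2(\ell_k+e_k)+p_{k+1}$, and let $A\equiv_q B$. Give $A$ a $k$-generic decoration, and take a $k$-frame $F$ for the empty tuple.

Choose a $k$-sealed set $Y$ of size at most $2(\ell_k+e_k)$ that contains $F\cup\mathrm{out}_k(F)$ and witnesses meeting all demands with empty base. There is a tuple $Z$ with $(A,Y)\equiv_{p_{k+1}}(B,Z)$. Decorate $B$ as in the second part of Lemma 9.

By Lemma 8(c), the map $Y\to Z$ restricts to a $k$-position. By Lemma 10, Duplicator wins the $k$-round game on the $\rho$-expansions. ∎

## 5. Failure for nowhere dense classes

We prove Proposition 3 by combining Gurevich's idea with the ordering argument of Nešetřil and Rödl [NR].

Fix $n\ge2$. Let $h$ be the number of pairs $(T,i)$ with $i\in T\subseteq[n]$. By Erdős and Hajnal [EH], for some $\varepsilon>0$ and arbitrarily large $N$ there is an $h$-uniform hypergraph with $N$ points, at least $N^{1+\varepsilon}$ edges, and girth greater than $n$. Repeatedly deleting points of degree below $N^\varepsilon$ leaves $N'\ge1$ points, each of degree at least $N^\varepsilon\geq n$.

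In each edge, independently label the points by the pairs $(T,i)$, using a uniformly random bijection. An edge is *good* for a linear order if, for every $T$, the points labelled $(T,\cdot)$ are consecutive within that edge. The probability that some order has no good edge is at most
$$N'!\,(1-1/h!)^{N'N^\varepsilon/h},$$
which is less than $1$ for large $N$. Fix a labelling for which every order has a good edge.

Form a graph $G_n$ from the points as follows. For each edge, add a *root* with $n$ *children*, and join its $i$-th child to the points labelled $(\cdot,i)$ in that edge. Colour the roots, children and points differently. The girth of $G_n$ exceeds $n$, so the class $\{G_n:n\ge2\}$ is nowhere dense.

Consider the following sentence:

> There are a root and an interval such that the children of that root adjacent to a point of the interval include the first child, exclude the last, and alternate along the order of the children.

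If it holds in an ordered $G_n$, then $n$ is even. Conversely, at a good edge every nonempty set of children is defined by an interval. So the sentence holds, under any order, exactly when $n$ is even.

Without the order, every FO sentence is eventually constant on the $G_n$. For large $n$, balls of a fixed radius are trees. A root is adjacent to $n$ children, a child to one root and at least $n$ points, and a point to at least $n$ children. Thus the local type of a vertex, of fixed rank and radius, eventually depends only on its colour.

A shortest cycle is isometric and has length greater than $n$, and every vertex is within distance $2$ of each colour. So, as $n$ grows, each colour has arbitrarily many vertices that are arbitrarily far apart. Gaifman's theorem completes the proof. ∎

## References

[Ao] D. R. Aoki, Order-invariant CFO contains local-order-invariant FO, arXiv:2611.01501.

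[BG] B. Bednarczyk, J. Grange, About the expressive power and complexity of order-invariance with two variables, *Log. Methods Comput. Sci.* 21 (2025).

[BS] M. Benedikt, L. Segoufin, Towards a characterization of order-invariant queries over tame graphs, *J. Symbolic Logic* 74 (2009).

[CV] R. Cole, U. Vishkin, Deterministic coin tossing with applications to optimal parallel list ranking, *Inform. and Control* 70 (1986).

[D+] P. G. Drange et al., Kernelization and sparseness: the case of dominating set, STACS 2016.

[DKT] Z. Dvořák, D. Král', R. Thomas, Testing first-order properties for subclasses of sparse graphs, *J. ACM* 60 (2013).

[E+] K. Eickmeyer et al., Model-checking on ordered structures, arXiv:1812.08003.

[EEH] K. Eickmeyer, M. Elberfeld, F. Harwath, Succinctness of order-invariant logics on depth-bounded structures, *ACM Trans. Comput. Log.* 18 (2017).

[EFG] M. Elberfeld, M. Frickenschmidt, M. Grohe, Order invariance on decomposable structures, LICS 2016.

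[EH] P. Erdős, A. Hajnal, On chromatic number of graphs and set-systems, *Acta Math. Acad. Sci. Hungar.* 17 (1966).

[EK] K. Eickmeyer, K. Kawarabayashi, Successor-invariant first-order logic on graphs with excluded topological subgraphs, arXiv:1605.01198.

[Ga] H. Gaifman, On local and non-local properties, *Proc. Herbrand Symposium*, 1982.

[GG] F. Ghasemi, J. Grange, Order-invariant cluster first-order logic on graph classes of bounded degree, MFCS 2026, arXiv:2604.27693.

[GKS] M. Grohe, S. Kreutzer, S. Siebertz, Deciding first-order properties of nowhere dense graphs, *J. ACM* 64 (2017).

[Gr] J. Grange, Successor-invariant first-order logic on classes of bounded degree, arXiv:2009.11758.

[GSc] M. Grohe, T. Schwentick, Locality of order-invariant first-order formulas, *ACM Trans. Comput. Log.* 1 (2000).

[GSe] J. Grange, L. Segoufin, Order-invariant first-order logic over hollow trees, CSL 2020.

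[HK] J. van den Heuvel, H. A. Kierstead, Uniform orderings for generalized coloring numbers, *European J. Combin.* 91 (2021), arXiv:1907.12149.

[Ko] V. Koponen, Random expansions of finite structures with bounded degree, arXiv preprint, 2024.

[Li] L. Libkin, *Elements of Finite Model Theory*, Springer, 2004.

[NO] J. Nešetřil, P. Ossona de Mendez, *Sparsity*, Springer, 2012.

[NR] J. Nešetřil, V. Rödl, On a probabilistic graph-theoretical method, *Proc. Amer. Math. Soc.* 72 (1978).
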